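# On the failure of boundary estimates for $\bar\partial$ on $q$-complete domains

Claude

*Autonomous unpublished manuscript*

*Mathematics Subject Classification:* 32W05, 32F10, 35N15.
*Keywords:* Cauchy–Riemann complex, Levi form, $q$-completeness, closed range.

## §1 Introduction

We show in this paper that counting the negative eigenvalues of the Levi form, which is enough to solve $\bar\partial$ inside a domain, is not enough to solve it with estimates at the boundary.

Let $\Omega\subset\mathbb C^n$ be a bounded domain with smooth boundary, and let $1\le q\le n-1$. Consider the condition

$$(L_q)\qquad\text{the Levi form of } b\Omega \text{ has at most } q-1 \text{ negative eigenvalues at each point.}$$

By Andreotti–Grauert [AG] and Eastwood–Suria [ES], it is equivalent to $H^{0,j}(\Omega)=0$ for all $j\ge q$. For $q=1$ it is pseudoconvexity. In that case $\bar\partial$ can also be solved in $L^2(\Omega)$, by Hörmander [H2], and in $C^\infty(\bar\Omega)$, by Kohn [K]. The problem is whether these two theorems hold for $(0,q)$-forms under $(L_q)$.

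The known positive answers all assume more. The classical theory [H2], [FK] requires $n-q$ strictly positive eigenvalues. Michel [M] treats a constant number of negative eigenvalues. Ho [Ho] asks that the sum of the $q$ smallest eigenvalues be nonnegative. Zampieri [Z] and Baracco–Zampieri [BZ] compare that sum with the trace of the Levi form on a subbundle. The most flexible hypothesis of this kind that we know is the weak $Z(q)$ condition of Harrington–Raich [HR]. To our knowledge, the question under $(L_q)$ alone has remained open.

We answer it in the negative. For every $2\le q\le n-1$ there is a domain satisfying $(L_q)$ on which $\bar\partial$ does not have closed range in $L^2_{0,q}$ (Theorem 5.1). Thus Hörmander's theorem extends to none of these degrees.

For $3\le q\le n-3$ much more goes wrong (Theorem 5.2). There are $\bar\partial$-closed forms, smooth up to the boundary, which have no primitive in any Sobolev space, of positive or negative order. Hence $H^{0,q}(\bar\Omega)$ is infinite dimensional, while $H^{0,q}(\Omega)=0$. All our domains are small smooth perturbations of a convex one.

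The method comes from the work of Hill and Nacinovich [HN] on the Poincaré lemma for $\bar\partial_M$, which develops that of Hörmander [H1] and of Andreotti–Fredricks–Nacinovich [AFN]. Solvability forces an a priori inequality, which one violates by a pair of forms carrying opposite exponential factors. The point of [HN] is that the Levi form may be degenerate, provided that the conormal direction lifts holomorphically along a complex submanifold tangent to the null directions.

Our boundaries contain such submanifolds, with constant conormal, and transversally to them we use the same kind of exponential factors. Along them, however, a Gaussian cannot be used to localize, since no point has the required signature. We use instead a chain whose boundary is much smaller than the chain itself. The main work, done in §4, is to build such a chain, with exponentially small boundary, without creating an extra negative eigenvalue.

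The use of chains for operators with a tube structure goes back to Treves [T]. Exponentially large fillings produced by repeated doubling are familiar from the Baumslag–Solitar groups and from the spanning discs of [HST]. Those constructions involve no convexity constraint.

Some consequences are listed in §6. In §7 we bound from below the growth of the interior solutions, and indicate the cases that we leave open.

## §2 A priori estimates

By a *test form* in an open set we mean a smooth $(n,n-q)$-form with compact support in it. If $u$ is a $(0,q-1)$-form with distribution coefficients and $\bar\partial u=f$ there, then every test form $g$ satisfies

$$\Big|\int f\wedge g\Big|=|\langle u,\bar\partial g\rangle|. \tag{2.1}$$

We call $u$ *extendible* if it is the restriction of a distribution on $\mathbb C^n$. This includes all elements of the Sobolev spaces $W^s(\Omega)$, $s\in\mathbb R$.

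**Proposition 2.1.** *Suppose that the maximal operator $\bar\partial:L^2_{0,q-1}(\Omega)\to L^2_{0,q}(\Omega)$ has closed range. Then there is $C$ such that*

$$\Big|\int f\wedge g\Big|\le C\,\|f\|_{L^2(\Omega)}\,\|\bar\partial g\|_{L^2(\Omega)} \tag{2.2}$$

*for all $f$ in the range and all test forms $g$ in $\Omega$.*

*Proof.* The open mapping theorem gives a solution with $\|u\|\le C\|f\|$. Apply (2.1). ∎

**Proposition 2.2.** *Let $0\in b\Omega$. For $N\ge N_0$ let $f_N=\bar\partial v_N$, where $v_N$ is a $(0,q-1)$-form smooth on $\bar\Omega$, and assume that*

$$\|f_N\|_{C^k(\bar\Omega)}\le C_ke^{C_k\sqrt N}\qquad\text{for all }k. \tag{2.3}$$

*Assume also that, for each neighborhood $V$ of $0$ and all large $N$, there are test forms $g_N$ in $\Omega\cap V$ with*

$$\Big|\int f_N\wedge g_N\Big|\ge cN^{-5},\qquad \int f_{N'}\wedge g_N=0\quad(N'\neq N), \tag{2.4}$$

$$\|\bar\partial g_N\|_{C^k}\le C_ke^{C_k\sqrt N}\,2^{-N}\qquad\text{for all }k. \tag{2.5}$$

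*Then the series $f^\mu=\sum_N2^{-\mu N}f_N$, $0<\mu<1$, converge in $C^\infty(\bar\Omega)$. No nontrivial finite linear combination of the $f^\mu$ has an extendible primitive on $\Omega\cap V$, for any $V$.*

*Proof.* Convergence follows from (2.3). Let $f$ be such a combination, and let $\mu$ be the least exponent occurring in it. By (2.4), $|\int f\wedge g_N|\ge c'N^{-5}2^{-\mu N}$ for large $N$. An extendible primitive has finite order $k$ on the bounded set $\Omega\cap V$. So (2.1) and (2.5) bound the same integral by $Ce^{C_k\sqrt N}2^{-N}$. This is impossible since $\mu<1$. ∎

## §3 Preliminaries on the domains and the test forms

The *index* of a real quadratic or Hermitian form is its number of negative eigenvalues. It is at most $j$ exactly when the form is nonnegative on some subspace of codimension $j$. In particular, adding a nonnegative form does not increase it.

We fix two smooth functions on $\mathbb R$. The first, $\theta$, is convex, vanishes on $(-\infty,0]$, and equals $s-1$ for $s\ge2$. The second, $\chi$, takes values in $[0,1]$, equals $1$ on $[-\frac12,\frac12]$, and has support in $(-1,1)$.

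We use coordinates

$$Z=(z,y,\zeta,w)\in\mathbb C^m\times\mathbb C^r\times\mathbb C^l\times\mathbb C,\qquad x=\operatorname{Re}z,\qquad q=r+2 .$$

Either $m=2$ and $r\ge0$, or $m=4$ and $r\ge1$. Given smooth functions $h_0,h_1\ge0$ on $\mathbb R^m$, put

$$\varphi=-h_0(x)-h_1(x)|y|^2,\qquad \rho=\varphi-\operatorname{Im}w+\theta(|Z|^2-100),\qquad \Omega=\{\rho<0\}. \tag{3.1}$$

**Lemma 3.1.** *There is $\eta\in(0,\frac12]$ such that, if $h_0,h_1$ have $C^1$ norm at most $\eta$, then $\Omega$ is a bounded domain with smooth boundary, diffeomorphic to a ball, and $0\in b\Omega$ when $h_0(0)=0$.*

*If moreover the complex Hessian of $\varphi$ has index at most $q-1$ everywhere, then $\Omega$ satisfies $(L_q)$. In this case $H^{0,j}(\{\rho<c\})=0$ for $j\ge q$ and $0\le c\le1$.*

*Proof.* The set $\{\rho\le1\}$ lies in the ball $|Z|<20$. There $\rho$ is $C^1$ close to $-\operatorname{Im}w+\theta(|Z|^2-100)$. This function is convex and takes negative values, so it has no critical point on its zero set. The first assertion follows.

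The function $\rho-\varphi$ is plurisubharmonic, so the complex Hessian of $\rho$ has index at most $q-1$. This gives $(L_q)$. It also shows that the exhaustion $-\log(c-\rho)+|Z|^2$ of $\{\rho<c\}$ has at least $n-q+1$ positive Hessian eigenvalues at each point. By the theorem of [AG], a manifold with such an exhaustion has no Dolbeault cohomology in degrees $j\ge q$. ∎

We assume from now on that $h_0,h_1$ have $C^1$ norm at most $\eta$.

**Lemma 3.2.** *Let $h\ge0$ be smooth on $\mathbb R^m$ and vanish to infinite order at its zeros. Put $u=-\log h$ where $h>0$.*

*(i) If the Hessian of $u$ is nonnegative, the complex Hessian of $-h(x)$ has index at most $1$.*

*(ii) If the Hessian of $u$ has index at most $1$, the complex Hessian of $-h(x)|y|^2$ has index at most $r+1$.*

*Proof.* At the zeros of $h$ both Hessians vanish. Elsewhere, write $\mathcal L u$ for the complex Hessian of $u(\operatorname{Re}z)$. It has the same index as the real Hessian of $u$. On vectors $X\in\mathbb C^m$ and $(X,Y)\in\mathbb C^m\times\mathbb C^r$, the two forms in the statement are

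$$h\big(\mathcal Lu(X)-|\partial u(X)|^2\big),\qquad h\big(|y|^2\mathcal Lu(X)-|Y-y\,\partial u(X)|^2\big).$$

Restrict the first to $\partial u(X)=0$, and the second to $Y=y\,\partial u(X)$. ∎

The functions $h_0,h_1$ will be built from rescaled models. Let

$$p_N=(1/N,0,\dots,0)\in\mathbb R^m,\qquad \Lambda_N(x)=N^4(x-p_N),\qquad B_N=\{|\Lambda_N(x)|\le1000N\}.$$

For $N\ge 10^4$ the balls $B_N$ are disjoint, and $N|x-p_N|\le1$ on $B_N$.

To a form $A=\sum A_I\,dx_I$ on $\mathbb R^m$ we associate $A^\flat=\sum A_I(\operatorname{Re}z)\,d\bar z_I$. Then $\bar\partial A^\flat=\frac12(dA)^\flat$.

Suppose we are given a $2$-form $F$ and an $(m-2)$-form $T$, smooth and supported in $B_N$, such that

$$\begin{gathered}\int F\wedge T=1,\qquad \int|F\wedge T|\le C,\qquad \operatorname{supp}dF\cap\operatorname{supp}T=\emptyset,\\ h_0=0\ \text{ on }\operatorname{supp}F,\qquad h_1=0\ \text{ on }\operatorname{supp}dF,\end{gathered} \tag{3.2}$$

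where $C$ is independent of $N$. Let $\tau\ge4N^2$.

If $r\ge1$, let $K$ be the Bochner–Martinelli form on $\mathbb C^r\setminus0$. It is $\bar\partial$-closed and of type $(0,r-1)$. Put $K_\tau=(1-\chi(\sqrt\tau\,|y|))K$. Then $\bar\partial K_\tau$ is supported in $|y|\le\tau^{-1/2}$ and has size $O(\tau^r)$. We normalize $K$ so that $\int\bar\partial K_\tau\wedge dy=1$, and define

$$f=\bar\partial\big(e^{i\tau w}F^\flat\wedge K_\tau\big)=e^{i\tau w}\big(F^\flat\wedge\bar\partial K_\tau+\bar\partial F^\flat\wedge K_\tau\big). \tag{3.3}$$

If $r=0$, we put $f=e^{i\tau w}F^\flat$. Since then $m=2$, we have $F=dA$ for a smooth $A$, and $f=2\bar\partial(e^{i\tau w}A^\flat)$. In both cases $f$ is a $(0,q)$-form with a smooth primitive on $\mathbb C^n$.

Next fix $0<R\le1$. Choose a smooth function $\omega(\zeta)$ of integral $1$ supported in $|\zeta|\le R$; it is omitted if $l=0$. Choose a smooth nondecreasing $\psi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set

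$$s=\operatorname{Im}w-\varphi,\qquad \chi_R=\chi(|\operatorname{Im}z|/R)\,\chi(|y|/R)\,\chi(\operatorname{Re}w/R),$$

$$\Psi=-i\tau w+N^2\sum_j(z_j-p_{N,j})^2-N^2w^2,$$

$$g=e^{\Psi}\chi_R\,T^\flat\wedge\Xi,\qquad \Xi=\bar\partial[\psi(\tau s)]\wedge\omega\,d\bar\zeta\wedge dZ. \tag{3.4}$$

Here $dZ$ and $d\bar\zeta$ are the products of all the corresponding differentials. On $\operatorname{supp}g$ we have $1/\tau\le s\le2/\tau$ and $|Z|<10$, so $\rho=-s<0$. Thus $g$ is a test form in $\Omega$. Since $\Psi$ is holomorphic and $\bar\partial\Xi=0$,

$$\bar\partial g=e^\Psi\big(\chi_R\,\bar\partial T^\flat+\bar\partial\chi_R\wedge T^\flat\big)\wedge\Xi. \tag{3.5}$$

**Lemma 3.3.** *For $N$ large, depending on $R$, and all $\tau\ge4N^2$:*

*(i) $\operatorname{Im}w\ge-1/\tau$ on $\bar\Omega\cap\operatorname{supp}f$.*

*(ii) $\operatorname{Re}\Psi\le4+\frac12\tau\varphi-N^2|\operatorname{Im}z|^2-N^2(\operatorname{Re}w)^2$ on $\operatorname{supp}g$.*

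*(iii) $|\int f\wedge g|\ge cN^{-m-1}$, with $c>0$ independent of $N$ and $\tau$.*

*Proof.* On $\bar\Omega$ we have $\operatorname{Im}w\ge\varphi$. By (3.2), $\varphi\ge-1/\tau$ on the support of $f$. This gives (i).

On $\operatorname{supp}g$ we have $|\varphi|\le1$ and $\operatorname{Im}w=\varphi+s$. Hence

$$\tau\operatorname{Im}w\le\tau\varphi+2,\qquad N^2(\operatorname{Im}w)^2\le\tfrac12\tau|\varphi|+1,\qquad N^2|x-p_N|^2\le1,$$

which gives (ii).

For (iii), note that the last term of (3.3) vanishes on $\operatorname{supp}T$, and that the factors $e^{\pm i\tau w}$ cancel in $f\wedge g$. The other factors already contain all of $d\bar z$, $d\bar y$, $d\bar\zeta$. So $\bar\partial[\psi(\tau s)]$ contributes only $\frac i2\tau\psi'(\tau s)\,d\bar w$. On the support of $f\wedge g$ we have $\chi(|y|/R)=1$ and $|\operatorname{Im}w|\le3/\tau$.

For $|v|\le1/N$, Cauchy's theorem gives

$$\int_{\mathbb R}e^{-N^2(t+iv)^2}dt=\int_{\mathbb R}e^{N^2(v+it)^2}dt=\frac{\sqrt\pi}N .$$

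Inserting the cutoffs in $\operatorname{Re}w$ and $\operatorname{Im}z$ changes the corresponding integrals by $O(e^{-N^2R^2/8})$. We integrate first in these variables, and then in $\operatorname{Im}w$, $\zeta$, $y$, $x$. Using (3.2) and the uniform $L^1$ bound for $\bar\partial K_\tau$, we obtain

$$\int f\wedge g=c_0N^{-m-1}+O(e^{-N^2R^2/8}),\qquad c_0\neq0.\qquad∎$$

## §4 A chain with exponentially small boundary

This section takes place in $\mathbb R^4$. Its result is the following.

**Proposition 4.1.** *There are a smooth $2$-form $F_*$ and positive constants $c$, $C_\gamma$ with the following property. For each $N\ge2$ there are a smooth function $H_N$, with $0\le H_N\le1$, and a smooth $2$-form $T_N$, such that:*

*(i) $F_*$, $H_N$, $T_N$ are supported in $|x|\le1000N$, and $|\partial^\gamma H_N|\le C_\gamma N^{|\gamma|}$, $|\partial^\gamma T_N|\le C_\gamma$.*

*(ii) $H_N$ vanishes to infinite order at its zeros. Elsewhere the Hessian of $-\log H_N$ has index at most $1$.*

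*(iii) $H_N\ge c$ on $\operatorname{supp}T_N$, and $H_N=0$ on $\operatorname{supp}dF_*$.*

*(iv) $\int F_*\wedge T_N=1$, and $|\partial^\gamma dT_N|\le C_\gamma2^{-N}$.*

The set $\{H_N>0\}$ will be a thin neighborhood of a union of cylinders over convex curves, arranged in $N$ levels of sixteen. Each cylinder below the last level passes through holes cut in the flat faces of four cylinders of the next level, two on each side of its middle. It hands over half of its weight at each hole. The weights are therefore halved from one level to the next, while the number of cylinders stays the same.

### The cylinders

Write $x=(x_0,x_1,x_2,x_3)$. For $k\ge1$ let $t_k$ be the coordinate $x_j$ with $j\in\{1,2,3\}$ and $j\equiv k \pmod 3$. Thus $t_{k+3}=t_k$. Let

$$A_k=\{\pm100k,\ \pm(100k+20)\}.$$

For $a\in A_k$ define the smooth convex function

$$d_{k,a}=\theta(|x_0|-10k)+\theta\big(|t_{k+1}-a-4\operatorname{sgn}a|-1\big)-2 .$$

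The definition of $\theta$ gives

$$d_{k,a}\le1\ \Longrightarrow\ |x_0|\le10k+4,\quad |a|-1\le(\operatorname{sgn}a)\,t_{k+1}\le|a|+9, \tag{4.1}$$

$$d_{k,a}=|a|-|t_{k+1}|\qquad\text{if }|x_0|\le10k,\ \ |t_{k+1}-a|\le1. \tag{4.2}$$

Also $|\nabla d_{k,a}|\ge\frac14$ where $d_{k,a}\ge-1$, because $\theta'\ge\frac14$ wherever $\theta\ge\frac12$.

Fix $0<\varepsilon\le\frac14$ with $\varepsilon\max\theta''\le\frac1{16}$, and put $\kappa=\varepsilon^2/(4N)$. A *label of level $k$* is a triple $\alpha=(k,a,b)$ with $1\le k\le N$, $a\in A_k$ and $b\in A_{k+1}$. We write $d_\alpha=d_{k,a}$ and set

$$D_\alpha=d_\alpha^2+(t_{k+2}-b)^2+\theta(|t_k|-100k-250)+\kappa k,\qquad U_\alpha=\{D_\alpha<\varepsilon^2\}.$$

So $U_\alpha$ surrounds a cylinder with axis $t_k$, whose cross section is the convex curve $d_\alpha=0$. For $k<N$, the *successors* of $\alpha$ are the four labels $\beta=(k+1,b,c)$, $c\in A_{k+2}$. For such a pair let

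$$J_{\alpha\beta}=\{d_\alpha<1,\ |t_{k+2}-b|<1,\ |t_k-c|<1\}.$$

**Lemma 4.2.** *(i) The Hessian of $D_\alpha$ has index at most $1$ on $U_\alpha$. It is nonnegative where $d_\alpha\ge0$.*

*(ii) For distinct labels, $\bar U_\alpha$ and $\bar U_\beta$ are disjoint unless one label is a successor of the other. No point lies in three of these sets.*

*(iii) If $\beta=(k+1,b,c)$ is a successor of $\alpha$, then $\bar U_\alpha\cap\bar U_\beta\subset J_{\alpha\beta}$, and on $J_{\alpha\beta}$*

$$\begin{aligned}D_\alpha&=d_\alpha^2+(t_{k+2}-b)^2+\kappa k,\\ D_\beta&=(t_k-c)^2+(t_{k+2}-b)^2+\kappa(k+1).\end{aligned} \tag{4.3}$$

*Proof.* The Hessian of $d_\alpha^2$ is $2\nabla d_\alpha\otimes\nabla d_\alpha+2d_\alpha\operatorname{Hess}d_\alpha$, and it involves only the variables $x_0,t_{k+1}$. It is nonnegative where $d_\alpha\ge0$. If $|d_\alpha|\le\varepsilon$, it is nonnegative on $\nabla d_\alpha$, by the choice of $\varepsilon$. The other terms of $D_\alpha$ are convex, which proves (i).

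On a set $\bar U_\alpha$ of level $k$, each of $|x_1|,|x_2|,|x_3|$ is at most $100k+252$, while $|t_{k+2}|\ge100k+99$. Hence levels differing by two or more do not meet. By (4.1), distinct sets of the same level do not meet either. If $(k,a,b)$ meets $(k+1,a',c)$, then $|t_{k+2}-b|\le\varepsilon$ at a common point, and (4.1) forces $a'=b$. This proves (ii) and the inclusion in (iii).

On $J_{\alpha\beta}$ we have $|x_0|\le10k+4$, so $d_\beta=|b|-|t_{k+2}|$ by (4.2). The terms $\theta(\cdot)$ in the axis variables vanish there for both labels. This gives (4.3). ∎

### The function $H_N$

For $\alpha=(k,a,b)$ let

$$X_\alpha=\{d_\alpha\le0,\ |t_{k+2}-b|\le\tfrac12\}$$

be the corresponding solid cylinder. We cut the holes by letting $U'_\beta$ be $U_\beta$ minus all the $X_\alpha$ of the preceding level. At level $1$ nothing is removed.

If $\bar U_\beta$ meets such an $X_\alpha$, then $\beta$ is a successor of $\alpha$ and the intersection lies in $J_{\alpha\beta}$. Moreover $J_{\alpha\beta}$ is disjoint from the holes cut in $U_\alpha$, since $|t_k|\ge100k+199$ on the former and $|t_k|\le100k$ on the latter.

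We glue with a standard regularized minimum. Choose a smooth even convex function $\nu$ with $\nu(s)=|s|/2$ for $|s|\ge1$, and put

$$M(A,B)=\frac{A+B}2-\frac\kappa2\,\nu\Big(\frac{2(A-B)}\kappa\Big).$$

Then $\min(A,B)-\kappa/4\le M\le\min(A,B)$, and $M=\min(A,B)$ when $|A-B|\ge\kappa/2$. Define

$$D=\begin{cases}D_\alpha&\text{at points lying in }U'_\alpha\text{ and in no other }U'_\beta,\\ M(D_\alpha,D_\beta)&\text{on }U'_\alpha\cap U'_\beta,\ \ \alpha\ne\beta,\\ +\infty&\text{elsewhere.}\end{cases}$$

**Lemma 4.3.** *The function $\min(D,\frac34\varepsilon^2)$ is continuous on $\mathbb R^4$. On the open set $\{D<\frac34\varepsilon^2\}$, the function $D$ is smooth, satisfies $|\partial^\gamma D|\le C_\gamma N^{|\gamma|}$, and has Hessian of index at most $1$.*

*Proof.* The formula for $D$ changes only across the boundary of some $U_\beta$, or across the rim of a hole.

On $\partial U_\beta$ we have $D_\beta=\varepsilon^2$. If the other function $D_\alpha$ is present and is less than $\varepsilon^2-\kappa/2$, then $D=D_\alpha$ on both sides. Otherwise $D>\frac34\varepsilon^2$ on both sides, because $\kappa\le\varepsilon^2/8$.

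At a point of $\bar U_\beta$ on the rim of the hole $X_\alpha$ we have $d_\alpha=0$. By (4.3), $D_\beta-D_\alpha\ge\kappa$ there. So the point belongs to $U'_\alpha$, and $D=D_\alpha$ near it. This proves continuity and smoothness. The bounds hold because the derivatives of $D_\alpha$ are bounded on $U_\alpha$, uniformly in $\alpha$ and $N$.

Where $D$ coincides locally with one $D_\alpha$, the index is at most $1$ by Lemma 4.2. It remains to consider $U'_\alpha\cap U'_\beta$, with $\beta$ a successor of $\alpha$. There $d_\alpha>0$, *because the hole has been removed*. Thus both $D_\alpha$ and $D_\beta$ have nonnegative Hessian, by Lemma 4.2(i) and (4.3). Now

$$\operatorname{Hess}D=(\tfrac12-\nu')\operatorname{Hess}D_\alpha+(\tfrac12+\nu')\operatorname{Hess}D_\beta-\frac{2\nu''}\kappa\,\nabla(D_\alpha-D_\beta)\otimes\nabla(D_\alpha-D_\beta).$$

Since $|\nu'|\le\frac12$, this form is nonnegative on a hyperplane. ∎

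We set

$$H_N=\exp\Big(-\frac1{\varepsilon^2/2-D}\Big)\quad\text{where }D<\varepsilon^2/2,\qquad H_N=0\quad\text{elsewhere.} \tag{4.4}$$

As $-\log H_N$ is a convex increasing function of $D$, Lemma 4.3 gives part (ii) of Proposition 4.1 and the assertions on $H_N$ in part (i).

### The form $T_N$

Choose a smooth nonincreasing function $\sigma$, equal to $1$ on $(-\infty,-\varepsilon/10]$ and to $0$ on $[\varepsilon/10,\infty)$, with $\sigma(s)+\sigma(-s)=1$. Put

$$G_k(t)=\sum_{a\in A_k,\ a>0}\sigma(|t|-a),\qquad P_k=\sum_{a\in A_k}\sigma(d_{k,a}).$$

Note that $G_k(t)=2$ for $|t|\le100k-1$, and $G_k(t)=0$ for $|t|\ge100k+21$. Define the $2$-forms

$$L_k=G_{k+2}(t_k)\,dP_k\wedge dG_{k+1}(t_{k+2}),\qquad S_k=P_k\,dG_{k+2}(t_k)\wedge dG_{k+1}(t_{k+2}).$$

They represent the walls and the caps of the cylinders of level $k$. Their derivatives are bounded uniformly in $k$, and their sum is exact:

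$$L_k+S_k=d\big[G_{k+2}(t_k)\,P_k\,dG_{k+1}(t_{k+2})\big].$$

Let

$$T_N=L_1+\sum_{k=1}^{N-1}(-2)^{1-k}\big(S_k-\tfrac12L_{k+1}\big)=\sum_{k=1}^N(-2)^{1-k}(L_k+S_k)-(-2)^{1-N}S_N .$$

The second expression shows that

$$dT_N=-(-2)^{1-N}dS_N. \tag{4.5}$$

The next lemma says that the caps cancel the walls of the following level inside the holes.

**Lemma 4.4.** *We have $D\le\varepsilon^2/3$ on $\operatorname{supp}T_N$.*

*Proof.* It is enough to place each point of the support in some $U'_\alpha$ with $D_\alpha<\varepsilon^2/3$. At a point of $\operatorname{supp}L_k$, some label of level $k$ satisfies

$$D_\alpha\le2(\varepsilon/10)^2+\kappa N<\varepsilon^2/3 .$$

This takes care of $L_1$, since there are no holes at level $1$.

Let $x\in\operatorname{supp}(S_k-\frac12L_{k+1})$. Suppose first that $x$ lies in no $X_\alpha$ of level $k$. Then $D_\beta(x)<\varepsilon^2/3$ for some $\beta$ of level $k+1$. This was just seen for $x\in\operatorname{supp}L_{k+1}$, and it follows from (4.3) for $x\in\operatorname{supp}S_k$. By assumption $x\in U'_\beta$.

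Suppose now that $x\in X_\alpha$, with $\alpha=(k,a,b)$. Near $x$ we have $P_k=\sigma(d_\alpha)$ and $G_{k+3}(t_{k+1})=2$. By (4.2),

$$P_{k+1}=\sigma(|b|-|t_{k+2}|)=1-\sigma(|t_{k+2}|-|b|),$$

so that $dP_{k+1}=-dG_{k+1}(t_{k+2})$. Therefore, near $x$,

$$S_k-\tfrac12L_{k+1}=\big(\sigma(d_\alpha)-1\big)\,dG_{k+2}(t_k)\wedge dG_{k+1}(t_{k+2}).$$

It follows that $|d_\alpha|$, $|t_{k+2}-b|$ and $|t_k-c|$ are at most $\varepsilon/10$ at $x$, for some $c\in A_{k+2}$. Then $x\in J_{\alpha\beta}$ with $\beta=(k+1,b,c)$. Hence $x\in U'_\alpha$ and $D_\alpha(x)<\varepsilon^2/3$. ∎

*Proof of Proposition 4.1.* Lemma 4.4 gives $H_N\ge e^{-6/\varepsilon^2}$ on $\operatorname{supp}T_N$. The bounds on $T_N$ and $dT_N$ follow from the definition and from (4.5). It remains to choose $F_*$.

Consider the open cube of side $2$ centered at $(0,0,100,200)$. The only $\bar U_\alpha$ meeting it is the one with $\alpha=(1,100,200)$. In this cube

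$$D_\alpha=(x_2-100)^2+(x_3-200)^2+\kappa,\qquad T_N=2\,d\sigma(100-x_2)\wedge d\sigma(x_3-200).$$

Take

$$F_*=c_1\,\chi(x_0)\chi(x_1)\chi(x_2-100)\chi(x_3-200)\,dx_0\wedge dx_1 .$$

On $\operatorname{supp}dF_*$, one of $|x_2-100|$, $|x_3-200|$ is at least $\frac12$, so $H_N=0$ there. Finally $\int F_*\wedge T_N=-2c_1(\int\chi)^2$, which equals $1$ for a suitable $c_1$ independent of $N$. ∎

## §5 The main theorems

**Theorem 5.1.** *Let $2\le q\le n-1$. There is a bounded domain $\Omega\subset\mathbb C^n$ with smooth boundary, diffeomorphic to a ball and satisfying $(L_q)$, such that the range of*

$$\bar\partial:L^2_{0,q-1}(\Omega)\to L^2_{0,q}(\Omega)$$

*is not closed.*

In the middle degrees no loss of derivatives can restore solvability.

**Theorem 5.2.** *Let $3\le q\le n-3$. There is a bounded domain $\Omega\subset\mathbb C^n$ with smooth boundary, diffeomorphic to a ball and satisfying $(L_q)$, with $0\in b\Omega$, for which the following hold.*

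*(i) $H^{0,j}(\Omega)=0$ for $j\ge q$, and $\bar\Omega$ has a basis of neighborhoods with the same property.*

*(ii) There is an infinite dimensional space $E$ of $\bar\partial$-closed $(0,q)$-forms, smooth on $\bar\Omega$, such that no nonzero $f\in E$ has an extendible primitive on $\Omega\cap V$, for any neighborhood $V$ of $0$.*

*(iii) $H^{0,q}(\bar\Omega)$ is infinite dimensional and not Hausdorff. For every real $s$, the range of $\bar\partial:W^s_{0,q-1}(\Omega)\to W^s_{0,q}(\Omega)$ is not closed.*

The first proof uses a simple planar model, and the second uses the model of §4.

**Proof of Theorem 5.1.** Take $m=2$, $r=q-2$ and $l=n-q-1$. Let $b(t)=\exp(-1/(\frac14-t^2))$ for $|t|<\frac12$, and $b(t)=0$ otherwise. Put

$$H(x)=\sum_{(i,j)\in\{-1,0,1\}^2\setminus\{(0,0)\}}b(x_1-i)\,b(x_2-j).$$

This function is positive exactly on eight open unit squares surrounding the central square $Q=(-\frac12,\frac12)^2$. On each of them $-\log H$ is convex. In (3.1) choose

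$$h_0=\sum_{N\ge N_0}e^{-\sqrt N}\,H\circ\Lambda_N,\qquad h_1=\eta. \tag{5.1}$$

The terms have disjoint supports, and the series converges with all derivatives. Its sum is small if $N_0$ is large, and vanishes to infinite order at its zeros. By Lemma 3.2(i), the complex Hessian of $\varphi$ has index at most $1+r=q-1$. So Lemma 3.1 applies.

Choose a $2$-form $F_*$ of integral $1$ supported in $Q$. Choose a function $T_*$, equal to $1$ near $\bar Q$ and supported in $(-\frac32,\frac32)^2$. Then $F=\Lambda_N^*F_*$ and $T=\Lambda_N^*T_*$ satisfy (3.2). The essential point is that $h_0>0$ *almost everywhere* on $\operatorname{supp}dT$.

Form $f$ and $g$ as in §3, with $R=1$. We have $|F|\le CN^8$ and $dF=0$, so Lemma 3.3(i) gives

$$\|f\|^2_{L^2(\Omega)}\le CN^{16}\tau^{r-1}.$$

The form $\Xi$ has size $O(\tau)$ and lives in a layer of thickness $1/\tau$ in $\operatorname{Im}w$. By (3.5) and Lemma 3.3(ii),

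$$\|\bar\partial g\|^2_{L^2}\le C\tau^{1-r}\Big(\int|dT|^2e^{-\tau h_0}dx+e^{-N^2/2}\Big)+C\tau e^{-\eta\tau/4}.$$

The three terms come from $dT$, from the cutoffs in $\operatorname{Im}z$ and $\operatorname{Re}w$, and from the cutoff in $y$. The constants do not depend on $N$ or $\tau$.

Fix $N$ and let $\tau\to\infty$. The integral tends to $0$ by dominated convergence. If the range were closed, (2.2) and Lemma 3.3(iii) would therefore give

$$N^{-6}\le C\,N^{16}e^{-N^2/2}$$

for all large $N$. This is false. ∎

**Proof of Theorem 5.2.** Take $m=4$, $r=q-2\ge1$ and $l=n-q-3\ge0$. With $H_N$ from Proposition 4.1, choose in (3.1)

$$h_0=0,\qquad h_1=\sum_{N\ge N_0}e^{-\sqrt N}\,H_N\circ\Lambda_N. \tag{5.2}$$

The $N$-th term is supported in $B_N$ and has $C^k$ norm at most $C_kN^{5k}e^{-\sqrt N}$. So $h_1$ is smooth, is small if $N_0$ is large, and vanishes to infinite order at its zeros. By Proposition 4.1(ii) and Lemma 3.2(ii), the complex Hessian of $\varphi$ has index at most $r+1=q-1$. Lemma 3.1 now gives the stated properties of $\Omega$, and (i).

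By Proposition 4.1, the forms $F=\Lambda_N^*F_*$ and $T=\Lambda_N^*T_N$ satisfy (3.2). Let $f_N$ and $g_N$ be the forms (3.3) and (3.4) with

$$\tau=e^{2\sqrt N}.$$

Here $f_N$ does not depend on $R$. Given $V$, we choose $R$ so small that $g_N$ is supported in $\Omega\cap V$ for all large $N$. We check the hypotheses of Proposition 2.2.

By Lemma 3.3(i), $|e^{i\tau w}|\le e$ on $\bar\Omega\cap\operatorname{supp}f_N$. Each derivative of the factors in (3.3) costs at most a constant times $\tau$. This gives (2.3).

The first part of (2.4) is Lemma 3.3(iii). The second part holds because the balls $B_N$ are disjoint.

On $\operatorname{supp}T$ we have $h_1\ge ce^{-\sqrt N}$. Lemma 3.3(ii) then gives, on $\operatorname{supp}g_N$,

$$|e^\Psi|\le C\exp\Big(-\tfrac c2e^{\sqrt N}|y|^2-N^2|\operatorname{Im}z|^2-N^2(\operatorname{Re}w)^2\Big).$$

In particular $e^\Psi$ is bounded. On the support of $\bar\partial\chi_R$, one of $|y|$, $|\operatorname{Im}z|$, $|\operatorname{Re}w|$ is at least $R/2$. There $|e^\Psi|\le C2^{-N}$ for large $N$.

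Thus the second term of (3.5) contains a factor $2^{-N}$. So does the first, by Proposition 4.1(iv). The remaining factors, and any fixed number of derivatives, cost only a power of $\tau$. This proves (2.5).

Proposition 2.2 gives (ii), with $E$ the span of the $f^\mu$. Each $f^\mu$ is the limit in $C^\infty(\bar\Omega)$ of its partial sums, and these have primitives smooth on $\bar\Omega$. Hence $E$ lies in the closure of each range mentioned in (iii), but meets that range only in $0$. This proves (iii). ∎

## §6 Examples

**1.** For $n=3$ and $q=2$, formula (5.1) gives the domain

$$\big\{(z,w)\in\mathbb C^2\times\mathbb C:\ \operatorname{Im}w>-h_0(\operatorname{Re}z)+\theta(|z|^2+|w|^2-100)\big\}.$$

Its Levi form is nowhere negative definite, and $H^{0,2}(\Omega)=0$. Yet $\bar\partial$ does not have closed range in $L^2_{0,2}(\Omega)$. So there is no bounded $\bar\partial$-Neumann operator in this degree. The same holds with any weight continuous on $\bar\Omega$, since such a weight gives an equivalent norm.

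**2.** For $n=6$ and $q=3$, formula (5.2) gives

$$\big\{(z,y,w)\in\mathbb C^4\times\mathbb C\times\mathbb C:\ \operatorname{Im}w>-h_1(\operatorname{Re}z)|y|^2+\theta(|Z|^2-100)\big\}.$$

Its Levi form has at most two negative eigenvalues. By Theorem 5.2(i), every $(0,3)$-form that is smooth and $\bar\partial$-closed in a *neighborhood* of $\bar\Omega$ has a primitive smooth on $\bar\Omega$. For smooth forms that are $\bar\partial$-closed only on $\bar\Omega$ this is false. Letting $N_0\to\infty$, we see that such domains approximate a convex domain in the $C^\infty$ topology.

**3.** Let $\rho$ be as in the proof of Theorem 5.1, and let $\Omega_t=\{\rho+t|Z|^2<0\}$ for small $t>0$. These domains increase to $\Omega$ as $t\to0$, and their Levi forms have at least $n-q$ positive eigenvalues. So (2.2) holds on each of them, by [H2].

The best constants tend to infinity as $t\to0$. Indeed, each test form used in §5 is supported in $\Omega_t$ for $t$ small, and the norm of $f$ only decreases under restriction. For $q=1$, by contrast, Hörmander's constant depends only on the diameter.

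## §7 Further remarks on the growth of solutions

The forms of Theorem 5.2 do have smooth primitives in the open set $\Omega$. The proof shows how fast these must grow.

**Theorem 7.1.** *Let $\Omega=\{\rho<0\}$ be the domain constructed for Theorem 5.2, and let $f=\sum_N2^{-N/2}f_N$. Every smooth solution of $\bar\partial u=f$ in $\Omega$ satisfies, for all small $\delta>0$,*

$$\sup_{\rho\le-\delta}|u|\ \ge\ \exp\big(\tfrac1{20}(\log\delta)^2\big).$$

*Proof.* The form $g_N$ is supported where $\rho\le-e^{-2\sqrt N}$. By (2.1), (2.4) and (2.5), the supremum of $|u|$ on that set is at least $cN^{-5}2^{N/2}e^{-C\sqrt N}$. For large $N$ this exceeds $2^{N/3}$. Choose the largest $N$ with $e^{-2\sqrt N}\ge\delta$. Then $N\ge\frac14(\log\delta)^2-1$, and the result follows since $\frac1{12}\log2>\frac1{20}$. ∎

Theorem 5.1 settles the $L^2$ problem in every degree $2\le q\le n-1$. Theorem 5.2 shows that $(L_q)$ does not imply solvability in $C^\infty(\bar\Omega)$, but only in the range $3\le q\le n-3$. We do not decide here whether smooth solvability can fail for $q=2$ or for $q\ge n-2$. Both constructions use flat functions, so they also leave open the case of real analytic boundaries.
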